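\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,algorithm}
\usepackage[round,authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fro}[1]{\|#1\|_{\rm F}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\Lmin}{\Lambda_{\min}}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}

\begin{document}

\title{Optimal Clustering from Any Test: A Lossless Search-to-Decision Reduction for Low-Rank Mixtures and Tensor PCA}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Computational barriers for clustering low-rank matrices are usually deduced from the presumed hardness of a detection problem. This paper proves the converse. Any algorithm that reliably distinguishes a randomly rotated low-rank mixture from pure noise can be used, as a black box, to estimate a singular direction of the population centers. The reduction has polynomial overhead and loses only a factor $1-\epsilon$ in signal. It holds for all sample sizes and dimensions, down to a polylogarithmic factor above the statistical limit. For the symmetric two-component model it delivers the minimax optimal clustering error $\exp(-(1-o(1))\Delta^2/8)$. For asymmetric tensor PCA of any order it recovers every factor at the optimal rate. In these two models, detection and optimal recovery therefore have the same computational threshold, leading constant included, for polynomial and superpolynomial time budgets alike. We also show that an algorithm which beats random guessing on $n$ labels by $n^{-1/2+\kappa}$ can be boosted to an optimal one at a constant multiple of the signal. No hardness conjecture is assumed.
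\end{abstract}

\section{Introduction}

Networks, brain images and multi-channel recordings often come as samples of matrices whose expectations have low rank. The \emph{low-rank mixture model} (LrMM) of \citet{lx22} describes $n$ such observations of size $d_1\times d_2$. Its simplest instance is
\begin{equation}\label{eq:two}
X_i=s_iM+E_i,\qquad s_i\in\{\pm1\},\quad i\in[n],
\end{equation}
with a low-rank center $M$ and standard Gaussian noise. Put $\Delta=2\fro{M}$ and $\Lmin=\sqrt n\,\sigma_{\min}(M)$, and suppose for now that $d_1=d_2=d$. \citet{lx22} showed that a low-rank Lloyd's algorithm attains the minimax clustering error $\exp(-\Delta^2/8)$ once it is well initialized. Their initialization needs $\Lmin^2\gtrsim d\sqrt n$. Without computational constraints, $M$ can be estimated as soon as $\Lmin^2\gg d+\sqrt{nd}$ \citep{lx23}. A gap of the same kind appears in tensor PCA \citep{mr14,zx18}.

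Most evidence for these gaps concerns a different task, \emph{detection}, in which one only decides whether the data are pure noise. A clustering algorithm yields a test by cross-validation \citep{lwb22,lx22}, so hardness of detection implies hardness of clustering. Sharp forms of this implication were developed for other models by \citet{dhss25} and \citet{li26}. The implication can be lossy. There is strong evidence that a planted dense subgraph is much easier to detect than to find \citep{sw22,bj23}. For tensor PCA, low-degree polynomials predict the same order of threshold for both tasks \citep{kwb19,kmw24,fs26}. These predictions concern a restricted class of algorithms, and the conjecture that would extend them to all algorithms is false in general \citep{mao26}. Accordingly, recent work on reductions keeps separate hardness assumptions for detection and for recovery \citep{bh26}.

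This leaves a basic question. If a new test beats the barrier, must there also be a new clustering algorithm? Such \emph{search-to-decision} reductions are known for planted clique \citep{aakmrx07,hs23,hs24}. They are also known, with a polynomial increase in the number of constraints, for sparse planted constraint problems \citep{app13,bsv19}. \citet{nr25} and \citet{nw26} turn tests into stronger tests, for planted clique and for Gaussian models respectively. We know of no search-to-decision reduction that preserves the signal strength in LrMM or tensor PCA. The difficulty is that a test returns one bit, each observation affects that bit very little, and the noise in the data cannot be redrawn.

Our contributions are as follows. First, for every mixture of bounded rank, we turn an arbitrary test into an estimator of a singular direction of the signal, at the cost of a factor $1-\epsilon$ (Theorem~\ref{thm:main}). Second, for model \eqref{eq:two} we obtain optimal estimation and clustering (Theorem~\ref{thm:cluster}), and for asymmetric tensor PCA of any order we recover all factors (Theorem~\ref{thm:pca}). The computational thresholds of these tasks thus coincide with that of detection (Corollary~\ref{cor:equiv}). Third, we prove an all-or-nothing law: up to a constant factor in signal, beating a random guess by $n^{-1/2+\kappa}$ is as hard as clustering optimally (Theorem~\ref{thm:weak}).

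Section~\ref{sec:method} introduces the model and the reduction. Section~\ref{sec:main} states its guarantees, and Section~\ref{sec:comp} draws the consequences for computational barriers. Section~\ref{sec:disc} discusses limitations. The proofs are in the appendix.

\section{Methodology}\label{sec:method}

\subsection{Background and notations}

Throughout, $d=d_1\ge d_2$, $N=nd_1d_2$ and $\ell=\log N$, and $N$ is sufficiently large. We write $\|\cdot\|$ for the Euclidean and operator norms, $\fro{\cdot}$ for the Frobenius norm of an array, and $\sigma_{\min}$ for the smallest nonzero singular value. The mode-$j$ matricization is $\mathscr M_j$ and the mode-$j$ product is $\times_j$. The standard normal distribution function is $\Phi$. The number of labels on which $\hat s$ and $s$ differ, minimized over a global sign, is $h_{\sf c}(\hat s,s)$. As usual in this literature, algorithms use real arithmetic, Gaussian sampling and eigendecompositions.

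\subsection{Low-rank mixtures and tests}

Stack the observations into a tensor
\[
\cX=\cM+\cE\in\RR^{d_1\times d_2\times n},
\]
where the $i$-th slice of $\cM$ is the center of the $i$-th observation and $\cE$ has i.i.d.\ standard normal entries. For $j=1,2$, let $P_j$ be the projector onto the column space of $\mathscr M_j(\cM)$. We assume only that $P_1$ and $P_2$ have rank at most a constant $r$. This covers every LrMM with boundedly many clusters of bounded rank, with arbitrary labels. The \emph{signal strength} is $\Lmin=\min_{j=1,2}\sigma_{\min}(\mathscr M_j(\cM))$.

\begin{definition}\label{def:test}
A possibly randomized test $\phi$ with values in $\{0,1\}$ \emph{$\eta$-detects} $\cM$ if
\[
\EE\,\phi(\cE)\le\eta\qquad\text{and}\qquad\EE\,\phi(\cM\times_1O_1\times_2O_2+\cE)\ge1-\eta,
\]
where $O_1,O_2$ are independent Haar orthogonal matrices. A unit vector $z\in\RR^{d_j}$, $j\in\{1,2\}$, is a \emph{$\delta$-hint} if $\|P_jz\|^2\ge\delta$.
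\end{definition}

Any test that works uniformly over the unknown singular vectors meets this definition. Nothing is assumed about its behavior at other signal levels or on other inputs.

\subsection{Extracting a direction from a test}

We work with the mode-2 matricization $X$ of the data. By rotation symmetry, strengthening the signal has the same effect on the test as appending a row that carries a little signal. Hence the Hessian of the smoothed test with respect to an extra row is a matrix $B$ that correlates with the signal. If the spectrum of $B$ is flat, this correlation is enough for PCA with weight matrix $B$ to succeed.

The obstacle is that the correlation may sit in a few large eigenvalues of $B$. We use symmetry twice to deal with them. First, a smooth equivariant matrix has a nearly flat spectrum unless it is unusually sensitive to the noise along the hidden subspaces. Second, the product of such a matrix with a signal direction is \emph{always} sensitive to that noise or aligned with those subspaces. Sensitivity can be measured by differentiating the algorithm, and the directions of high sensitivity are hints. The matrices that record it, which we call influence matrices, resemble the gradient outer products of multi-index regression \citep{hjps01}. Algorithm~\ref{alg:main} gives the outline, and Appendix~\ref{sec:proofmain} specifies each step.

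\begin{algorithm}[!htbp]
\caption{One trial of the reduction (repeated $N^{O(1)}$ times)}\label{alg:main}
\textbf{Input}: the data and oracle access to a test $\phi$.
\begin{enumerate}
\item Split the data into a main copy, which keeps almost all of the signal, and weak independent copies.
\item Average $\phi$ over rotations and a little added noise, and apply $\Phi^{-1}$. Compute its smoothed Hessian $B$ with respect to an extra row.
\item Do one of the following at random.
\begin{enumerate}
\item Output an eigenvector of an influence matrix of $B$.
\item Choose a band of moderate eigenvalues of $B$ and use it to run PCA on a weak copy.
\item Smooth the large-eigenvalue part of $B$ to get $H$. Run a power iteration weighted by $H$ on weak copies. Output an iterate, or use one to build a vector $\zeta$ and output an eigenvector of an influence matrix of $H\zeta$.
\end{enumerate}
\end{enumerate}
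\end{algorithm}

\section{Optimal Clustering from an Arbitrary Test}\label{sec:main}

\subsection{General mixtures}

\begin{theorem}\label{thm:main}
Fix $\epsilon\in(0,1)$ and $r\ge1$. There are constants $\eta,C_*>0$ and an algorithm, using $N^{O(1)}$ operations and calls to $\phi$, with the following property. Suppose that $\phi$ $\eta$-detects $\theta\cM$ for some $0<\theta\le1-\epsilon$. Then on input $\cM+\cE$, with probability at least $1-1/N$:
\begin{enumerate}
\item[(i)] the algorithm computes a list that contains an $\ell^{-C_*}$-hint;
\item[(ii)] if in addition
\begin{equation}\label{eq:snr}
\Lmin^2\ge\ell^{C_*+5}\big(d+\sqrt{nd}\big),
\end{equation}
it outputs unit vectors $\hat u,\hat v$ with $\|P_1\hat u\|\ge1-o(1)$ and $\|P_2\hat v\|\ge1-o(1)$.
\end{enumerate}
The algorithm is given neither $\cM$ nor $\theta$.
\end{theorem}

\emph{Discussion of the conditions.} Up to its logarithmic factor, \eqref{eq:snr} is necessary for consistent estimation by any method, already in rank one \citep{lx23}. The theorem thus covers essentially the whole conjectured hard regime. The test enters only as an oracle, so it may be quantum or may run in subexponential time. Subexponential tests are known to exist in the hard regime of tensor PCA \citep{wem19}.

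A test whose power exceeds its level by only a constant also suffices, at the price of a constant factor in signal. One splits the data into a bounded number of independent copies, rotates each at random, and thresholds the number of rejections.

\subsection{The two-component model}

\begin{theorem}\label{thm:cluster}
Consider model \eqref{eq:two} under the assumptions of Theorem~\ref{thm:main}, including \eqref{eq:snr}. With $N^{O(1)}$ operations and calls to $\phi$ one can compute $\hat M$ such that, with probability $1-o(1)$,
\begin{equation}\label{eq:est}
\min_{c\in\RR}\fro{c\hat M-M}\le C\sqrt{\frac{d+\ell}{n}}\Big(1+\frac1{\fro M}\Big).
\end{equation}
Suppose further that $M$ has known rank and bounded condition number, each cluster has at least $n/4$ members, and $d,\Delta\to\infty$. Then one can also compute $\hat s$ such that, with probability $1-o(1)$,
\begin{equation}\label{eq:clu}
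n^{-1}h_{\sf c}(\hat s,s)\le\exp\Big(-(1-o(1))\frac{\Delta^2}8\Big).
\end{equation}
\end{theorem}

The exponent in \eqref{eq:clu} is minimax optimal \citep[Theorem~3]{lx22}. For $d\ge\ell$, the right side of \eqref{eq:est} is the minimax estimation rate of \citet{lx23}. In particular, the spectral initialization of \citet{lx22}, together with its condition $\Lmin^2\gtrsim d\sqrt n$, can be replaced by any successful test.

\subsection{Tensor PCA}

\begin{theorem}\label{thm:pca}
Fix $k\ge3$ and $\epsilon\in(0,1)$. There are $\eta,C>0$ such that the following holds for
\[
\cX=\Lambda\,u_1\otimes\cdots\otimes u_k+\cE,\qquad\Lambda^2\ge d(\log d)^C,
\]
with unit vectors $u_j\in\RR^d$. Suppose that a test has both errors at most $\eta$ at some strength at most $(1-\epsilon)\Lambda$, when the $u_j$ are independent and uniform. Then for all $u_1,\dots,u_k$, an algorithm with $d^{O(1)}$ operations and calls to the test achieves $\max_j\sin\angle(\hat u_j,u_j)\le C\sqrt d/\Lambda$ with probability $1-o(1)$.
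\end{theorem}

The rate $\sqrt d/\Lambda$ is minimax optimal \citep{zx18}. Conversely, an estimator yields a test by evaluating an independent copy of the data at $\hat u_1\otimes\cdots\otimes\hat u_k$. So the detection and recovery forms of the tensor PCA conjecture are equivalent in this model.

\section{Computational Barriers}\label{sec:comp}

We say that a task is \emph{solved at $M$} if it is accomplished with probability $1-o(1)$ in model \eqref{eq:two} with center $O_1MO_2^\top$, for Haar $O_1,O_2$.

\begin{corollary}\label{cor:equiv}
Fix $\epsilon\in(0,1)$. Let $(M,s)$ satisfy the model assumptions of Theorem~\ref{thm:cluster}, with the constant $C_*$ that corresponds to $\epsilon/2$. Consider the following tasks:
\begin{enumerate}
\item[(a)] detection with vanishing errors;
\item[(b)] finding $\hat M\neq0$ with $|\cos\angle(\hat M,M)|\ge1/2$;
\item[(c)] clustering with $o(n)$ errors;
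\item[(d)] attaining both \eqref{eq:est} and \eqref{eq:clu}.
\end{enumerate}
If one of them is solved at $(1-\epsilon)M$ in time $T$, then all of them are solved at $M$ in time $N^{O(1)}T$.
\end{corollary}

The implication from (c) to (a) is the argument of \citet[Theorem~5]{lx22}. By the corollary, hardness of detection is necessary for their clustering barrier as well as sufficient.

A random guess has clustering error $1/2-O(n^{-1/2})$. The next result shows that any polynomial improvement on this margin is already as hard as optimal clustering.

\begin{theorem}\label{thm:weak}
Fix $\kappa,c_0,\eta>0$, and let $n\to\infty$ with $n\le d_1d_2$ and $d_2\ge\log^2n$. Suppose that in model \eqref{eq:two}, with uniformly random labels and a randomly rotated $M$, an algorithm achieves
\[
n^{-1}h_{\sf c}(\hat s,s)\le\tfrac12-n^{-1/2+\kappa}
\]
with probability at least $c_0$. Then for a constant $C=C(\kappa,c_0,\eta)$, a test with $N^{O(1)}$ operations and calls to this algorithm $\eta$-detects the mixture with centers $\pm CM$, for every label vector. Hence, under the model assumptions of Theorem~\ref{thm:cluster}, the rates \eqref{eq:est} and \eqref{eq:clu} are attained with polynomial overhead at a constant multiple of $M$.
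\end{theorem}

\section{Discussions}\label{sec:disc}

Our results identify the computational thresholds with one another. They do not locate them, which still requires a hardness assumption.

For a general mixture, Theorem~\ref{thm:main} returns one direction on each side and not a full clustering. More should not be expected without further assumptions, because a single strong component makes detection easy whatever the other components are.

The proof uses Gaussian noise and independent rotations of two modes. It does not cover tests that work only for Boolean singular vectors, or the symmetric model $\Lambda u^{\otimes k}$. These cases remain open, as does the polylogarithmic window excluded by \eqref{eq:snr}.

\appendix

\section{Proofs of Main Theorems}

Constants $c,C$ may change from line to line and depend only on the fixed parameters of the theorem being proved. A probability is \emph{noticeable} if it is at least $N^{-C}$. The letters $E,Z,g$ denote standard Gaussian arrays. We use three elementary facts.

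\begin{itemize}
\item[(F1)] If $\sum_i\mu_i^2\le1$, an observation $\Theta+E$ can be split into independent \emph{copies} $\mu_i\Theta+E_i$. One applies an orthogonal matrix, whose first column begins with the $\mu_i$, to the data and to independent noise arrays. This is Gaussian cloning \citep{bbh18}.
\item[(F2)] An event of probability $\pi$ under $\Theta+E$ has probability at least $\pi^2/3$ under $\Theta'+E$ if $\fro{\Theta-\Theta'}\le1$. This is Cauchy--Schwarz applied to the likelihood ratio.
\item[(F3)] If $\EE V\ge N^{-C}$ and $\EE V^2\le N^C$, then $V\ge\EE V/2$ with noticeable probability. This is the Paley--Zygmund inequality.
\end{itemize}

Let $U_\rho F(X)=\EE_ZF(\rho X+\sqrt{1-\rho^2}Z)$. If $F(\Theta+E)=\sum_kF_k(E)$ is the Hermite expansion by degree, then at $X=\Theta/\rho+E$,
\begin{equation}\label{eq:ou}
U_\rho F(X)=\sum_k\rho^kF_k(E),\qquad\EE\fro{\nabla U_\rho F(X)}^2=\sum_kk\rho^{2k}\,\EE\fro{F_k}^2.
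\end{equation}

Call $F$ \emph{computable} if $\fro F\le N^C$ everywhere and $F$ can be evaluated at any point, to any inverse polynomial mean squared error, with polynomially many operations and oracle calls. By Monte Carlo averaging, the expected output of a bounded polynomial-time algorithm is computable. Lipschitz functions of computable functions are computable, and so are their Gaussian averages with polynomial weights. This includes $U_\rho F$ and
\[
\nabla U_\rho F(X)=\rho(1-\rho^2)^{-1/2}\,\EE_Z\big[F(\rho X+\sqrt{1-\rho^2}Z)\otimes Z\big].
\]
We nest these operations only a bounded number of times.

The first part of the next lemma is due to \citet{bl96}. The second is a form of reverse hypercontractivity \citep{bor82}; related amplification arguments appear in \citet{hs24} and \citet{nw26}. The lemma after it is standard. All lemmas are proved in Appendix~\ref{sec:lemmas}.

\begin{lemma}\label{lem:amp}
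Let $f$ take values in $[0,1]$ and let $\rho\in(0,1)$ be fixed. Unless $U_\rho f$ is constant, $\Phi^{-1}\circ U_\rho f$ is $\rho/\sqrt{1-\rho^2}$-Lipschitz. If $\EE f(\Theta+E)\ge N^{-C}$, then for each $a>0$ there is $C'$ such that $U_\rho f(\Theta/\rho+E)\ge N^{-C'}$ with probability at least $1-N^{-a}$.
\end{lemma}

\begin{lemma}\label{lem:pca}
Let $Y=\Theta+E$ have $k$ rows, let $W\succeq0$ be fixed, and let $t,K\ge1$. Suppose that
\[
\|\Theta W\Theta^\top\|\ge K\big(\sqrt{k+t}\,\fro W+(k+t)\|W\|\big).
\]
With probability at least $1-4e^{-t}$, the leading eigenvector $z$ of $YWY^\top$ satisfies $z^\top\Theta W\Theta^\top z\ge(1-C_0K^{-1/2})\|\Theta W\Theta^\top\|$, where $C_0$ is an absolute constant.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

Fix $\rho\in[3/4,1)$ with $\rho^7\ge1-\epsilon$. In this proof, ``hint'' means an $\ell^{-C}$-hint.

\paragraph{Step 1: Reductions and notations.}
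Split off a copy with signal $\rho\cM$ and reserve the remainder for Step 6. It suffices to design a trial that, given signal $\rho^2\cM$, returns a hint with noticeable probability. Indeed, apply Lemma~\ref{lem:amp} to the success probability of the trial given its input. It shows that $N^C$ trials on independent dilutions of the copy $\rho\cM+\cE$ produce a hint with probability $1-O(N^{-2})$. This proves (i). A trial may guess among polynomially many alternatives, so we may treat the cases below separately.

If $\fro\cM>N$, the leading left singular vector of the mode-2 matricization is a hint with high probability. If $d_2\le\ell^2$, a random unit vector in $\RR^{d_2}$ is a hint with constant probability. Assume that neither holds.

The trial guesses $\rho^{-7}\theta\in(0,1]$ to within $N^{-3}$ and dilutes the signal by this factor. It then multiplies mode 2 by a Haar matrix $O$ and deletes the last row of the matricization. With probability at least $N^{-3r}$, the projection of the last row of $O$ by $P_2$ has norm at most $N^{-3}$. In that case there is an orthogonal $O'$ with $\|O-O'\|\le2N^{-3}$ whose last row is annihilated by $P_2$. Write
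\[
\theta\,O'\mathscr M_2(\cM)=\begin{pmatrix}S\\0\end{pmatrix},\qquad S\in\RR^{q\times p},\quad q=d_2-1,\quad p=d_1n.
\]
The test $\eta$-detects this signal, and the signal held by the trial is within distance $1$ of $\rho^{-5}S$. A hint for $S$ gives a hint for $\cM$ after undoing $O$. By (F2), we may therefore assume that the trial receives $\rho^{-5}S+E$.

From now until Step 6, $P_1$ and $P_2$ refer to $S$. An observation $\rho^{-k}S+E$ is said to be at \emph{level $k$}. By (F1), the trial has a level-4 observation $X^+$ and, independently, $m$ \emph{fresh copies} $\mu S+E$ with $\mu^2=(1-\rho^2)/m$, for an $m$ of its choice. Lower levels are obtained by diluting $X^+$.

A function $F$ with values in the symmetric $p\times p$ matrices is \emph{equivariant} if
\[
F(O_2XR^\top)=RF(X)R^\top,\qquad R=O_1\otimes I_n,
\]
for all orthogonal $O_1,O_2$. The operator $U_\rho$ preserves this property. Put $\Pi=(I-P_1)\otimes I_n$, and let $E^\circ=(I-P_2)E\,\Pi$ be the part of the noise orthogonal to both signal spaces.

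Let $F$ be a smooth function of $X$ with values in $\RR^p$ or $\RR^{p\times p}$. Its rows are indexed by $[d_1]\times[n]$, and $F_{a\cdot}$ denotes the rows with first index $a$. Index the entries of $X$ by $(a,b,i)\in[d_1]\times[q]\times[n]$. The \emph{influence matrices} of $F$ are
\[
(J_1)_{aa'}=\inp{F_{a\cdot}}{F_{a'\cdot}}+\sum_{b,i}\inp{\partial_{abi}F}{\partial_{a'bi}F},\qquad(J_2)_{bb'}=\sum_{a,i}\inp{\partial_{abi}F}{\partial_{ab'i}F}.
\]
They are positive semidefinite. Their total mass and their mass on the signal spaces are
\[
\sT(F)=\tr J_1+\tr J_2=\fro F^2+2\fro{\nabla F}^2,\qquad\sS(F)=\inp{P_1}{J_1}+\inp{P_2}{J_2}.
\]
Both are nonnegative quadratic forms in $F$. Apply the Gaussian Poincar\'e inequality conditionally on $E^\circ$, and use $I-(I-P_1)\otimes(I-P_2)\preceq P_1\otimes I+I\otimes P_2$. This gives
\begin{equation}\label{eq:poincare}
\EE\fro{(I-\Pi)F}^2+\EE\fro{F-\EE[F\mid E^\circ]}^2\le\EE\,\sS(F).
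\end{equation}

\begin{lemma}\label{lem:infl}
Let $F$ possibly depend on additional independent randomness, and suppose that $F$ and $\nabla F$ can be evaluated to any inverse polynomial accuracy. Suppose that $\EE\sT(F)\le\sigma$, $\EE\sS(F)\ge\delta\sigma\ge N^{-C}$ and $\EE\sT(F)^2\le N^C$. Then a randomly chosen eigenvector of the evaluated influence matrices is a $\delta/2$-hint with noticeable probability.
\end{lemma}

\paragraph{Step 2: From the test to a matrix.}
We show that for any constant $L$, if $\eta$ is small enough, there is a computable equivariant $A$ such that at level 1,
\begin{equation}\label{eq:merit}
\EE\tr(SAS^\top)\ge L,\qquad\EE\fro A^2\le1/q.
\end{equation}

Let $\bar\phi$ be the average of $\phi$ over its internal randomness and over rotations of modes 1 and 2. Set $f=\eta+(1-2\eta)\bar\phi$ and $h=\Phi^{-1}\circ U_\rho f$. Then $h$ is a bounded, computable, rotation invariant function of a $(q+1)\times p$ matrix. By Lemma~\ref{lem:amp}, $\fro{\nabla h}^2\le1/(1-\rho^2)$.

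Write $h(X;g)$ when the first $q$ rows form $X$ and the last row is $g$. Let $X_t=\sqrt t\rho^{-1}S+E$ and $\psi(t)=\EE h(X_t;g)$. At $t=0$, the mean of $U_\rho f$ is at most $2\eta$. Markov's inequality gives
\[
\psi(0)\le(1-2\sqrt\eta)\,\Phi^{-1}(\sqrt\eta)+2\sqrt\eta\,\Phi^{-1}(1-\eta),
\]
and the same bound holds for $-\psi(1)$. Thus $\psi(1)-\psi(0)\to\infty$ as $\eta\to0$, uniformly in everything else.

Define the computable equivariant function $G(X)=\EE_g[h(X;g)(gg^\top-I)]$. By invariance, the mean of $h$ at a signal $\Theta$ depends only on $\Theta^\top\Theta$. Let $y_j$ be the $j$-th row of $\rho^{-1}S$, and give it its own scale $\sqrt{t_j}$. Placing the signal $\tau y_j$ in the last row changes $\Theta^\top\Theta$ exactly as replacing $t_j$ by $t_j+\tau^2$ does. Differentiating twice at $\tau=0$ shows that twice the derivative of the mean in $t_j$ equals $\EE\,y_j^\top Gy_j$. Summing over $j$,
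\[
2\psi'(t)=\rho^{-2}\,\EE\tr\big(SG(X_t)S^\top\big),\qquad0<t\le1.
\]

To bound $G$, rotate so that $S$ has at most $r$ nonzero rows. This does not change the law of $G(X_t)$. Expand $h$ in Hermite polynomials of the noise. Then $\EE\fro{G(X_t)}^2$ is twice the squared $L^2$ norm of the terms of degree exactly two in the last row. There are at least $q+1-r$ rows without signal, and they are exchangeable. A term of total degree $k$ has degree two in at most $k/2$ rows. Hence
\[
(q+1-r)\,\EE\fro{G(X_t)}^2\le\EE\fro{\nabla h}^2\le1/(1-\rho^2).
\]
By Jensen's inequality, $A=\sqrt{(1-\rho^2)/2}\int_0^1U_{\sqrt t}\,G\,dt$ satisfies \eqref{eq:merit} when $\eta$ is small.

\paragraph{Step 3: Flatness of the spectrum.}
Let $B=U_\rho A$, evaluated at level 2. By \eqref{eq:ou}, it satisfies \eqref{eq:merit} and $\EE\sT(B)\le C/q$. If $\EE\sS(B)\ge\ell^{-4}/q$, Lemma~\ref{lem:infl} gives a hint. Otherwise \eqref{eq:poincare} and the symmetry of $B$ give
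\begin{equation}\label{eq:bulk}
\EE\fro{B-\Pi\,\EE[B\mid E^\circ]\,\Pi}^2\le2\ell^{-4}/q.
\end{equation}
The next lemma controls the part of $B$ that depends only on $E^\circ$.

\begin{lemma}\label{lem:flat}
Let a group act orthogonally on Euclidean spaces $\mathcal V$ and $\mathcal H$. Let $F$ map a standard Gaussian vector in $\mathcal V$ to a symmetric operator on $\mathcal H$. Suppose $F$ is square integrable and $F(ox)=oF(x)o^\top$ for all group elements $o$. Let $F_k$ be its Hermite component of degree $k$. If every nonzero invariant subspace of $\mathcal H\otimes\mathcal V^{\otimes j}$ has dimension at least $D$ for all $0\le j\le k$, then
\[
\EE\tr F_k^4\le9^k\big(\EE\fro{F_k}^2\big)^2/D.
\]
Moreover, suppose that the signed permutations of $\RR^{D_1}$ act on a tensor product through an odd number of its factors, fewer than $D_1$. Then every nonzero invariant subspace has dimension at least $D_1$. If the signed permutations of $\RR^{D_2}$ act in the same way on other factors, the dimension is at least $D_1D_2$.
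\end{lemma}

Apply the lemma to $F(E^\circ)=\Pi\,\EE[A(\rho^{-1}S+E)\mid E^\circ]\,\Pi$. Here $\mathcal V$ is the space in which $E^\circ$ lives, $\mathcal H$ is the range of $\Pi$, and the group consists of the pairs $(O_1,O_2)$ that fix the two signal spaces pointwise. In $\mathcal H\otimes\mathcal V^{\otimes j}$, the matrix $O_1$ acts on $j+1$ factors and $O_2$ acts on $j$ factors. One of these numbers is odd. So we may take $D=q-r$, and
\begin{equation}\label{eq:s4}
\EE\tr F_k^4\le2\cdot9^kq^{-3}\qquad\text{whenever }k+1<q-r.
\end{equation}

Let $\hat B$ be a symmetric, polynomially bounded evaluation of $B$ with mean squared error at most $N^{-10}$. We rotate the input at random and undo the rotation afterwards, so that $\hat B$ is equivariant in law. Write $\hat B_{>\tau}$ for its spectral part with eigenvalues above $\tau>0$. For any decomposition $\hat B=B'+B''$ into symmetric matrices,
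\begin{equation}\label{eq:hw}
\fro{\hat B_{>\tau}}^2\le16\tau^{-2}\tr B'^4+4\fro{B''}^2.
\end{equation}
To see this, use the Hoffman--Wielandt inequality to write the eigenvalues as $\lambda_i=\lambda_i'+e_i$, where $\lambda_i'$ are those of $B'$ and $\sum e_i^2\le\fro{B''}^2$. If $\lambda_i>\tau$, then either $\lambda_i\le2|e_i|$, or $\lambda_i\le2|\lambda_i'|$ and so $\lambda_i^2\le16\lambda_i'^4/\tau^2$.

Let $j_*=O(\log\ell)$ be the smallest integer with $\rho^{j_*}\le\ell^{-4}$. For $0\le j\le j_*$, take $B'=\sum_{k\le j/2}\rho^kF_k$. By \eqref{eq:s4} and Minkowski's inequality, $\EE\tr B'^4\le C3^jq^{-3}$. Since $\Pi\,\EE[B\mid E^\circ]\,\Pi=\sum_k\rho^kF_k$, inequality \eqref{eq:bulk} gives $\EE\fro{B''}^2\le C\rho^j/q$. As $\rho\ge3/4$, we conclude from \eqref{eq:hw} that
\begin{equation}\label{eq:tail}
q\,\EE\fro{\hat B_{>2^j/q}}^2\le C\rho^j,\qquad0\le j\le j_*.
\end{equation}
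The constant here does not depend on $L$ or $\eta$.

\paragraph{Step 4: Moderate eigenvalues.}
Split the positive part of $\hat B$ into spectral blocks. Block $B_0$ has the eigenvalues in $(0,1/q]$. For $1\le j\le j_*$, block $B_j$ has those in $(2^{j-1}/q,2^j/q]$. Block $B_\infty$ has the rest. In this step suppose that $\EE\tr(SB_\infty S^\top)\le1$. Then $\EE\sum_{j\le j_*}\tr(SB_jS^\top)\ge L-2$. Define
\[
w_j=\rho^j+\sqrt q\,\fro{B_j}+q\fro{B_j}^2.
\]
By \eqref{eq:merit} and \eqref{eq:tail}, $\EE\sum_{j\le j_*}w_j\le C_1$, with $C_1$ independent of $L$. Put $L'=(L-3)/C_1$. By (F3), with noticeable probability some $j\le j_*$ satisfies
\[
\tr(SB_jS^\top)\ge L'w_j.
\]
The trial guesses this $j$ and takes two fresh copies $Y,Y'$, so that $\mu$ is a constant. We now fix $L$, and hence $\eta$, so that $\mu^2L'/r$ is a sufficiently large absolute constant.

If $j=0$, then $q\|B_0\|\le1$ and $\|SB_0S^\top\|\ge(L'/r)(1+\sqrt q\fro{B_0})$. By Lemma~\ref{lem:pca} with $t=3$, the leading eigenvector of $YB_0Y^\top$ is a $1/2$-hint with probability at least $1/2$.

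If $j\ge1$, let the $k$ columns of $V$ be an orthonormal basis of the range of $B_j$. Since $\|B_j\|\le2^j/q$ and $\fro{B_j}\ge\sqrt k\,2^{j-1}/q$,
\[
r\|SV\|^2\ge q2^{-j}\tr(SB_jS^\top)\ge\tfrac12L'\big(q(\rho/2)^j+\sqrt{qk}+k\big).
\]
Apply Lemma~\ref{lem:pca} to $(YV)^\top$ with $W=I_q$, and multiply the resulting eigenvector by $V$. With probability at least $1/2$, this gives a unit vector $z\in\RR^p$ with $\|Sz\|^2\ge\|SV\|^2/2\ge q\ell^{-C}$. Now $Y'z=\mu Sz+g$. With constant probability, its projection by $P_2$ has norm at least $\mu\|Sz\|$ and the remainder has norm at most $2\sqrt q$. So $Y'z/\|Y'z\|$ is a hint.

\paragraph{Step 5: Large eigenvalues.}
Now suppose that $\EE\tr(SB_\infty S^\top)>1$. The function $H_0(X)=c\ell^2\,\EE[B_\infty\mid X]$ is computable and equivariant. Let $H=U_\rho H_0$, evaluated at level 3. By \eqref{eq:ou} and \eqref{eq:tail} with $j=j_*$,
\begin{equation}\label{eq:H}
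\EE\tr(SHS^\top)\ge c\ell^2,\qquad\EE\fro H^2\le1/q,\qquad\EE\sT(H)\le C/q.
\end{equation}
Consider the deterministic set
\[
\mathcal Y=\big\{y\text{ in the row space of }S:\ \|y\|\le N,\ \EE\|Hy\|^2\ge1/(4q)\big\}.
\]
We first obtain a hint or a noisy observation of some $y\in\mathcal Y$. We then show that such an observation gives a hint.

\subparagraph{Step 5.1: Power iteration.}
Let $\hat H$ be a symmetric, polynomially bounded evaluation of $H$ with mean squared error at most $N^{-10}$. Put $\Sigma=\EE[S\hat H^2S^\top]$ and $\nu^2=\tr(\Sigma^\dagger S\hat H^2S^\top)$, where $\dagger$ is the pseudoinverse. Then $\EE\nu^2\le r$. Almost surely, $\|\hat HS^\top a\|^2\le\nu^2a^\top\Sigma a$ for all $a$. Let $\beta$ be the top eigenvalue of $S\hat HS^\top$ and let $e$ be a corresponding unit eigenvector. By \eqref{eq:H} and (F3), with noticeable probability
\begin{equation}\label{eq:beta}
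\beta\ge c\ell^2\big(1+\nu+\sqrt q\,\fro{\hat H}\big).
\end{equation}

Condition on such an $\hat H$. Let $T=\lceil\ell\rceil$ and take $2T+1$ fresh copies, so that $\mu^2\asymp1/\ell$. Start from a uniform unit vector $a_0\in\RR^q$. With constant probability, $|\inp e{a_0}|\ge1/(2\sqrt q)$. For $t<T$, use two new copies $Y,Y'$ to set
\[
\xi=Y'\hat HY^\top a_t,\qquad a_{t+1}=\xi/\|\xi\|.
\]
Conditionally on the past, there are independent standard Gaussian vectors $g,g'$ with
\[
\xi=\mu^2S\hat HS^\top a_t+\mu S\hat Hg+\|\hat H(\mu S^\top a_t+g)\|\,g'.
\]
Call the iteration good if $\|\hat Hg\|\le2\fro{\hat H}$, $\|g'\|\le2\sqrt q$, and neither of the last two terms opposes the first along $e$. By symmetry and Markov's inequality, this has conditional probability at least $(3/8)^2$. So all $T$ iterations are good with noticeable probability.

Consider a good iteration in which $q\mu^2a_t^\top\Sigma a_t<1$ and $a_{t+1}$ is not a $1/2$-hint. Then
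\[
|\inp e\xi|\ge\mu^2\beta|\inp e{a_t}|,\qquad\|\xi\|\le\sqrt2\,\|(I-P_2)\xi\|\le6\big(\nu+\sqrt q\,\fro{\hat H}\big).
\]
By \eqref{eq:beta}, $|\inp e{a_{t+1}}|\ge c\ell|\inp e{a_t}|\ge3|\inp e{a_t}|$. This cannot happen $T$ times in a row. Hence some iterate $a$ is a $1/2$-hint or satisfies $q\mu^2a^\top\Sigma a\ge1$.

The trial guesses this iterate. If the first outcome has noticeable probability, we are done. Otherwise the second has probability at least $N^{-C_2}$ for some constant $C_2$. On that event $y=\mu S^\top a$ lies in $\mathcal Y$, because $\hat H$ is close to $H$ in mean square. The last fresh copy then provides
\[
\zeta=Y^\top a=y+g,
\]
with $g$ independent of $X^+$ and of $y$.

\subparagraph{Step 5.2: A reflection argument.}
First fix a deterministic $y\in\mathcal Y$. Consider the reflections $O_j=2P_j-I$ and $R=O_1\otimes I_n$. The map $X\mapsto O_2XR^\top$ fixes $S$. It also fixes $E^\circ$, on which the two signs cancel. So it preserves the conditional law of $X$ given $E^\circ$. Since $Ry=y$, equivariance shows that the map sends $Hy$ to $RHy$. As $\Pi R=-\Pi$, we obtain
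\[
\Pi\,\EE[Hy\mid E^\circ]=0.
\]
Together with \eqref{eq:poincare}, this gives $\EE\sS(Hy)\ge\EE\|Hy\|^2$.

On the other hand, $Hy=U_\rho(H_0y)$ and $\|H_0y\|\le N^C$. So the degrees above $C\ell$ contribute at most $1/q$ to the gradient in \eqref{eq:ou}. Since $\EE\|Hy\|^2\ge1/(4q)$, it follows that $\EE\sT(Hy)\le C\ell\,\EE\|Hy\|^2$.

Now let $\zeta=y+g$ and consider the function $X\mapsto H(X)\zeta$. Averaging the two quadratic forms over $g$ and using \eqref{eq:H},
\[
\EE\sS(H\zeta)\ge\EE\|Hy\|^2,\qquad\EE\sT(H\zeta)=\EE\sT(Hy)+\EE\sT(H)\le C\ell\,\EE\|Hy\|^2.
\]
Lemma~\ref{lem:infl} gives a $c/\ell$-hint with noticeable probability, uniformly over $y\in\mathcal Y$.

\subparagraph{Step 5.3: Dependence between the two stages.}
The vector $y$ from Step 5.1 depends on $X^+$. We run Step 5.2 on a new dilution of $X^+$, and let $\pi_y(X^+)$ be its success probability given $X^+$ and $y$. The set $\mathcal Y$ contains a $1$-net of at most $(3N)^r$ points. By Lemma~\ref{lem:amp} and a union bound, with probability at least $1-N^{-C_2}/2$ we have $\pi_y(X^+)\ge N^{-C}$ at every net point. By (F2), applied to $\zeta$, the same then holds for all $y\in\mathcal Y$ with a larger $C$. This event and the second outcome of Step 5.1 occur together with probability at least $N^{-C_2}/2$. So the trial returns a hint with noticeable probability, and (i) is proved.

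\paragraph{Step 6: Proof of (ii).}
Split the reserved data into a bounded number of copies $\mu\cM+\cE$ with $\mu$ constant. Each operation below uses a new copy. For unit vectors $u,v$, put
\[
\mathsf e(u,v)=\|\cM\times_1u^\top\times_2v^\top\|^2.
\]
For each $v\in\RR^{d_2}$ in the list, contract a copy with $v$ and let $u$ be the leading left singular vector of the resulting $d_1\times n$ matrix. Treat list elements in $\RR^{d_1}$ symmetrically. If $v$ is an $\ell^{-C_*}$-hint, then $\cM\times_2v^\top$ has rank at most $r$ and squared Frobenius norm at least $\ell^5(d+\sqrt{nd})$. Lemma~\ref{lem:pca}, with $W=I_n$ and $t=3\ell$, shows that the resulting pair has $\mathsf e(u,v)\ge2\ell^4(d+\sqrt{nd})$.

Choose the pair $(u_0,v_0)$ whose contraction with a new copy has the largest squared norm. With probability $1-O(N^{-2})$, these squared norms equal $n+\mu^2\mathsf e+O(\sqrt{n\ell}+\ell+\sqrt{\mathsf e\ell})$ for all $N^C$ pairs. Hence
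\begin{equation}\label{eq:pair}
\mathsf e(u_0,v_0)\ge\ell^4\big(d+\sqrt{nd}\big).
\end{equation}
Finally, contract new copies with $v_0$ and with $u_0$, and let $\hat u$ and $\hat v$ be the leading left singular vectors. By \eqref{eq:pair}, Lemma~\ref{lem:pca} applies with $K\to\infty$. It gives $\|P_1\hat u\|,\|P_2\hat v\|\ge1-o(1)$. The total failure probability is $O(N^{-2})$. \qed

\subsection{Proof of Theorem \ref{thm:cluster}}

We continue from \eqref{eq:pair} with further reserved copies. Suppose that $\fro W=1$ and that $b=\inp WM$ satisfies $nb^2\ge\ell^3(d+\sqrt{nd})$. By \eqref{eq:pair}, this holds for $W=u_0v_0^\top$. From two new copies $(Y_i)$ and $(Y_i')$, form the weights $\omega_i=\inp W{Y_i}=\mu bs_i+g_i$ and the matrix
\[
\|\omega\|^{-1}\sum_i\omega_iY_i'=\alpha M+Z,\qquad\alpha=\mu\inp\omega s/\|\omega\|.
\]
With probability $1-o(1)$, $\alpha^2\ge cn\min(1,b^2)$ and $\|Z\|\le C\sqrt{d+\ell}$. The best rank-$r$ approximation $W'$ of this matrix satisfies $\fro{W'-\alpha M}\le2\sqrt{2r}\|Z\|$. Therefore
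\[
\fro{W'/\alpha-M}\le C\sqrt{(d+\ell)/n}\,\big(1+1/|b|\big).
\]
The right side is $o(|b|)$, and $|b|\le\fro M$. So the normalized $W'$ has inner product at least $\fro M/2$ with $M$ in absolute value. Repeating the operation with it gives \eqref{eq:est}.

Label observation $i$ by the sign of $\inp{\hat M}{Y_i''}$, using another copy. Up to a global sign, each label is wrong with probability at most $\Phi(-c\Delta)=o(1)$. So there are $o(n)$ errors with probability $1-o(1)$.

We now apply Theorem~1 of \citet{lx22} to the original data. For two balanced clusters with bounded ranks and condition numbers, it states the following. If the initial labels have $o(n)$ errors and $\Delta^2/(1+d/n)\to\infty$, then $t$ iterations of the low-rank Lloyd's algorithm give error rate at most $\exp(-(1-o(1))\Delta^2/8)+2^{-t}$, with probability at least $1-e^{-\Delta}-e^{-cd}$. The separation condition follows from \eqref{eq:snr} and $\Delta\to\infty$. Since the number of errors is an integer, $t=\lceil\log_2(2n)\rceil$ gives \eqref{eq:clu}. \qed

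\subsection{Proof of Theorem \ref{thm:pca}}

Precede the test by random rotations of all modes, and merge modes $3,\dots,k$ into the sample mode. The test then $\eta$-detects every rank-one tensor of the given strength. Divide the slack $\epsilon$ among three stages.

In the first stage, randomly rotate and permute the $k$ modes, apply Theorem~\ref{thm:main}(i), and return a random element of the list in the original coordinates. By symmetry, for each $j$ it has squared overlap at least $\ell^{-C_*}$ with $u_j$ with the same noticeable probability. In the second stage, Lemma~\ref{lem:amp} gives polynomial-size lists that contain such a vector for every $j$, with probability $1-o(1)$.

In the third stage we use three fresh copies. For each $k$-tuple from the lists and each $j$, contract the first copy along all modes except $j$, and normalize. For the good tuple, the contraction is $\alpha_ju_j+g$ with $\alpha_j^2\ge c\Lambda^2\ell^{-kC_*}\gg d$. So its refined vectors have overlaps $1-o(1)$. Select the refined tuple whose tensor product has the largest absolute inner product with the second copy. The noise in these inner products is uniformly $O(\sqrt\ell)=o(\Lambda)$, so the selected tuple also has overlaps $1-o(1)$. One more contraction, with the third copy, gives $\alpha_ju_j+g$ with $|\alpha_j|\ge c\Lambda$ and $\|g\|\le2\sqrt d$. \qed

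\subsection{Proof of Corollary \ref{cor:equiv}}

Task (d) includes (b) and (c). Suppose that (b) or (c) is solved at $(1-\epsilon)M$. Given data at $(1-\epsilon/2)M$, split off a copy at $(1-\epsilon)M$, run the algorithm on it, and let $(Y_i)$ be the remaining copy. For (b), normalize $\hat M$ and reject if $\sum_i\inp{\hat M}{Y_i}^2\ge n+\ell\sqrt n$. For (c), reject if $\|\sum_i\hat s_iY_i\|\ge\ell\sqrt{nd}$. By independence, both tests have level $o(1)$. By \eqref{eq:snr}, both have power $1-o(1)$. So in every case we have a test for $\theta M$ with $\theta\le1-\epsilon/2$. Diluting the data gives (a) at $M$, and Theorem~\ref{thm:cluster} gives (d) at $M$. \qed

\subsection{Proof of Theorem \ref{thm:weak}}

Symmetrize the algorithm by random rotations of modes 1 and 2 and a random signed permutation of the samples. It then succeeds with probability at least $c_0$ for every label vector and every rotation of $M$. Put
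\[
Q_0(\cX)=n^{-1}\EE[\hat s\hat s^\top\mid\cX],\qquad Q_{t+1}=U_{1/\sqrt2}\,Q_t.
\]
Each $Q_t$ is computable and positive semidefinite, with diagonal entries $1/n$. It is invariant under rotations of modes 1 and 2, and equivariant under signed permutations of the samples.

\paragraph{Step 1: Flatness under the null.}
Apply Lemma~\ref{lem:flat} to pure noise, with $\mathcal H=\RR^n$ and $k\le2\log_2n$. If $j$ is even, the sample mode occurs an odd number of times in $\mathcal H\otimes\mathcal V^{\otimes j}$. If $j$ is odd, both other modes do. So we may take $D=\min(n,d_1d_2)=n$.

Let $m_t=\EE\fro{Q_t(\cE)}^2\le1$, and let $Q_{t,k}$ be the Hermite components of $Q_t$. Since $\tr Q_t=1$, H\"older's inequality gives $\EE\tr Q_t^{4/3}\le m_t^{1/3}$. It then gives
\[
\EE\inp{Q_{t,k}}{Q_t}\le(\EE\tr Q_{t,k}^4)^{1/4}\,m_t^{1/4}\le3^{k/2}n^{-1/4}m_t^{3/4}.
\]
Therefore $m_{t+1}=\sum_k2^{-k}\EE\inp{Q_{t,k}}{Q_t}\le8n^{-1/4}m_t^{3/4}+n^{-2}$. By induction, $nm_t\le Cn^{(3/4)^t}$. Fix $t$ with $(3/4)^t\le\kappa$, so that $m_t\le Cn^{-1+\kappa}$.

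\paragraph{Step 2: The test and its level.}
Let $Q,Q'$ be the values of $Q_t$ on two independent copies, each with centers $\pm2^{t/2}M$ under the alternative. Put $A=Q-I/n$, $A'=Q'-I/n$ and $\gamma=n^{-1+2\kappa}$. Reject if
\[
\max\big(\fro Q^2,\fro{Q'}^2\big)>\gamma\qquad\text{or}\qquad\inp A{A'}>\gamma/n.
\]
Evaluation errors of size $n^{-10}$ change only the constants below. Under the null, the first event has probability $O(n^{-\kappa})$. By the sign symmetry, distinct entries of $A$ above the diagonal are uncorrelated, and by the permutation symmetry they have equal variances. Hence $\EE\inp A{A'}^2\le2m_t^2/(n(n-1))=o(\gamma^2/n^2)$. So the level is $o(1)$.

\paragraph{Step 3: Power.}
By equivariance we may take $s=(1,\dots,1)$. Put $w=s/\sqrt n$, $\beta=w^\top Qw$ and $\beta'=w^\top Q'w$. A successful run has $\inp{\hat s}s^2/n^2\ge4\gamma$. With probability at least $c_0/2$ over a copy, the conditional success probability is at least $c_0/2$. Hence $\beta,\beta'\ge c_0\gamma$ with probability at least $c_0^2/4$.

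Suppose that this occurs and that the first criterion does not reject. Since $Q\succeq0$, we have $\|Qw\|^2\le\|Q\|\beta\le\sqrt\gamma\,\beta$. So $\|Aw\|^2\le C\sqrt\gamma\,\beta$, and likewise for $A'$. These conditions and the law of $A'$ are invariant under permutations. We may therefore fix $A,A'$ and conjugate $A'$ by a uniform permutation.

The symmetric matrices with zero diagonal split into three inequivalent irreducible representations of the symmetric group, of dimensions $1$, $n-1$ and $n(n-3)/2$. The second consists of the matrices with off-diagonal entries $x_i+x_j$, where $\sum_ix_i=0$. The component of $A$ in it has squared norm at most $2n\|Aw\|^2/(n-2)$. Schur orthogonality now gives
\[
\EE\inp A{A'}=\frac n{n-1}\Big(\beta-\frac1n\Big)\Big(\beta'-\frac1n\Big),\qquad\operatorname{Var}\inp A{A'}\le C\Big(\frac{\gamma\beta\beta'}n+\frac{\gamma^2}{n^2}\Big).
\]
Since $n\gamma\to\infty$, the mean is at least $\beta\beta'/2\gg\gamma/n$ and the variance is $o((\beta\beta')^2)$. So the second criterion rejects with conditional probability $1-o(1)$, and the power is at least $c_0^2/5$.

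Repeat the test on a bounded number of independent pairs of copies, and reject if any repetition rejects. The power becomes at least $1-\eta$ and the level stays $o(1)$. By (F1), this costs a constant factor in signal. \qed

\section{Proofs of Technical Lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:amp}}

By the Neyman--Pearson lemma for two Gaussian laws with equal covariance,
\[
U_\rho f(X')\le\Phi\Big(\Phi^{-1}\big(U_\rho f(X)\big)+\rho(1-\rho^2)^{-1/2}\fro{X-X'}\Big).
\]
This is the Lipschitz bound. The second claim is trivial if $U_\rho f$ is constant. Otherwise let $V=\Phi^{-1}(U_\rho f(\Theta/\rho+E))$. Since $\EE\Phi(V)\ge N^{-C}$, we have $\Phi(V)\ge N^{-C}/2$ with probability at least $N^{-C}/2$. By Gaussian concentration, the median of $V$ is at least $-O(\sqrt\ell)$. A second application gives $V\ge-O(\sqrt\ell)$ with probability at least $1-N^{-a}$. On this event $\Phi(V)\ge N^{-C'}$. \qed

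\subsection{Proof of Lemma \ref{lem:pca}}

Let $\Xi=YWY^\top-\Theta W\Theta^\top-(\tr W)I$. For a fixed unit vector $x$ and $g=E^\top x$,
\[
x^\top\Xi x=2\inp{W\Theta^\top x}g+(g^\top Wg-\tr W).
\]
The first term is Gaussian with variance at most $4\|W\|\|\Theta W\Theta^\top\|$. The second obeys Bernstein's inequality. Take a union bound over a $1/4$-net of size $9^k$. With probability at least $1-4e^{-t}$,
\[
\|\Xi\|\le C\Big(\sqrt{(k+t)\|W\|\|\Theta W\Theta^\top\|}+\sqrt{k+t}\,\fro W+(k+t)\|W\|\Big)\le CK^{-1/2}\|\Theta W\Theta^\top\|.
\]
The leading eigenvector satisfies $z^\top\Theta W\Theta^\top z\ge\|\Theta W\Theta^\top\|-2\|\Xi\|$. \qed

\subsection{Proof of Lemma \ref{lem:infl}}

The variable $\sS(F)-\frac\delta2\sT(F)$ has mean at least $\delta\sigma/2$. By (F3), it is at least $\delta\sigma/4$ with noticeable probability. Evaluate the influence matrices as positive semidefinite matrices $\hat J_1,\hat J_2$ whose total error in trace norm is at most $\delta\sigma/8$, except on an event of half that probability. Then, with noticeable probability,
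\[
\sum_{j=1,2}\inp{P_j-\tfrac\delta2I}{\hat J_j}>0.
\]
Expanding in the eigenbases shows that some eigenvector $z$ of some $\hat J_j$ has $\|P_jz\|^2>\delta/2$. It is chosen with probability at least $1/(2d)$. \qed

\subsection{Proof of Lemma \ref{lem:flat}}

We bound the fourth moment by contractions, as in \citet{np05}, and then bound the contractions by symmetry. Write $(F_k)_{ab}=I_k(K_{ab})$, where $I_k$ is the multiple Wiener integral and $K_{ab}=K_{ba}\in\mathcal V^{\otimes k}$ is a symmetric tensor. Then $\EE\fro{F_k}^2=k!\fro K^2$, and $K$ is invariant under the group.

Let $K_{(j)}$ be $K$ viewed as a map from $\mathcal H\otimes\mathcal V^{\otimes(k-j)}$ to $\mathcal H\otimes\mathcal V^{\otimes j}$. The eigenspaces of $K_{(j)}K_{(j)}^\top$ are invariant, so each has dimension at least $D$. Therefore $\|K_{(j)}\|^2\le\fro K^2/D$ and
\[
\fro{K_{(j)}^\top K_{(j)}}^2\le\fro K^4/D.
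\]
The product formula for multiple integrals gives
\[
(F_k^2)_{ab}=\sum_{j=0}^kj!\binom kj^2I_{2k-2j}\Big(\sum_cK_{ac}\otimes_jK_{cb}\Big),
\]
where $\otimes_j$ contracts $j$ indices. Over all $a,b$, the kernels on the right form the matrix $K_{(j)}^\top K_{(j)}$. Integrals of different orders are orthogonal, and symmetrizing a kernel does not increase its norm. Hence
\[
\EE\tr F_k^4=\EE\fro{F_k^2}^2\le\frac{\fro K^4}D\sum_{j=0}^k(j!)^2\binom kj^4(2k-2j)!.
\]
The last sum is the fourth moment of the monic Hermite polynomial of degree $k$. By hypercontractivity it is at most $9^k(k!)^2$. This proves the first claim.

For the second claim, an invariant subspace splits into joint eigenspaces of the diagonal sign matrices. These are labelled by subsets $T\subset[D_1]$, namely the coordinates that occur an odd number of times among the indices. The size of $T$ is odd and smaller than $D_1$. If one label occurs, the permutations force all $\binom{D_1}{|T|}\ge D_1$ labels of the same size to occur. With two groups, the labels are pairs of subsets and the counts multiply. \qed

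\end{document}
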